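# Transport exponents of Harper operators equal the dimensions of the density of states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bellissard, Guarneri and Schulz-Baldes proved the lower bound $\beta(p)\ge D(1-p)$ for phase-averaged transport, for Roth frequencies and $0<p<1$. For operators of Harper type, including the critical almost Mathieu operator, we prove the equality $\beta(p)=D(1-p)$ predicted by Piéchon. It holds for every irrational frequency when $0<p\le2$, and for all $p>0$ at Roth frequencies. The threshold $2$ is sharp. For arbitrary smooth elements of the rotation algebra we prove equality for $p\le1$ at Roth frequencies. As a consequence, the critical almost Mathieu operator has anomalous, strictly sub-ballistic transport for almost every frequency.

## 1. Introduction

### 1.1 Setting

Let $\alpha\in(0,1)$ be irrational. The rotation algebra $\mathcal A_\alpha$ is the universal C\*-algebra generated by unitaries $W_m$, $m\in\mathbb Z^2$, with
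$$W_lW_m=e^{i\pi\alpha(l_1m_2-l_2m_1)}W_{l+m}.$$
Its trace is $\tau(W_m)=\delta_{m,0}$, and $\mathcal M$ is its weak closure on $L^2(\tau)=\ell^2(\mathbb Z^2)$. Write $\hat A(m)=\tau(W_m^*A)$ and $\|A\|_r=\tau(|A|^r)^{1/r}$. The operator norm is $\|A\|$. The automorphisms $\rho_\xi(W_m)=e^{i\xi\cdot m}W_m$ have generators $\partial_1,\partial_2$.

Put $U=W_{(1,0)}$ and $V=W_{(0,1)}$. For $\omega\in\mathbb R/\mathbb Z$, the representation $A\mapsto A_\omega$ on $\ell^2(\mathbb Z)$ sends $U$ to the right shift and $V$ to multiplication by $e^{2\pi i(\omega-n\alpha)}$.

An element $A$ is *smooth* if $\hat A$ decays faster than any power. It has *range $R$* if $\hat A$ is supported in $[-R,R]^2$. A self-adjoint element of range $1$ is of **Harper type**. This class contains the triangular lattice model, all extended Harper models, and the critical almost Mathieu operator
$$H_4=U+U^*+V+V^*.$$

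Let $H=H^*$ have spectrum $\Sigma$ and density of states $\mathcal N(\cdot)=\tau(1_\cdot(H))$. Put $B(x,r)=[x-r,x+r]$ and $\nu(x,r)=\mathcal N(B(x,r))$. For $p>0$ define
$$\mathcal E_p(A)=\sum_m|m|^p|\hat A(m)|^2,\qquad M_p(T)=\frac1{2T}\int_{-T}^T\mathcal E_p(e^{-itH})\,dt,\qquad I_p(r)=\int\nu(x,r)^{-p}\,d\mathcal N(x).$$
With $\lim^+=\limsup$ and $\lim^-=\liminf$, the transport exponents and generalized dimensions are
$$\beta^\pm(p)={\lim_{T\to\infty}}^{\!\pm}\ \frac{\log(1+M_p(T))}{p\log T},\qquad D^\pm(1-p)={\lim_{T\to\infty}}^{\!\pm}\ \frac{\log I_p(1/T)}{p\log T}.$$
For a Borel set $\Delta$ with $\mathcal N(\Delta)>0$, define $\beta^\pm(\Delta;p)$ and $D^\pm(\Delta;1-p)$ in the same way from $e^{-itH}1_\Delta(H)$ and $\mathcal N|_\Delta$.

These $\beta^\pm$ are the exponents $\beta^\pm_{\rm 2D}$ of [BGS]. The phase-averaged moments on the chain are
$$\int_0^1\sum_n|n|^p|\langle\delta_n,A_\omega\delta_0\rangle|^2d\omega=\sum_m|m_1|^p|\hat A(m)|^2,\qquad A=e^{-itH}1_\Delta(H).$$
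Suppose $H$ is invariant under $W_m\mapsto W_{Sm}$, where $S\in SL(2,\mathbb Z)$ has order $3$, $4$ or $6$. Then $\hat A(Sm)=\hat A(m)$. Since $S$ has no real eigenvalue, $|m|\asymp|m_1|+|(Sm)_1|$. So **for symmetric $H$, such as $H_4$, the $\beta^\pm$ are also the phase-averaged exponents $\beta_{\rm 1D}^\pm$**.

The frequency $\alpha$ is *Roth* if its consecutive continued fraction denominators $q<q'$ satisfy $q'\le C_\gamma q^{1+\gamma}$ for every $\gamma>0$.

### 1.2 Previous results

Piéchon [P] predicted $\beta(p)=D(1-p)$ for the Harper model on heuristic and numerical grounds. The main theorem of [BGS] states that
$$\beta^\pm(\Delta;p)\ge D^\pm(\Delta;1-p)\qquad\text{if }\alpha\text{ is Roth},\ H\in C^2(\mathcal A_\alpha),\ 0<p<1.\tag{1.1}$$
For these operators it improves the general bounds of Guarneri, Combes and Last (see [L]) and of [BGT]. I know of no later improvement of (1.1).

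Upper bounds on transport are known in other settings: self-similar Jacobi matrices [GS], the Fibonacci Hamiltonian [DT, DGY], and operators with positive Lyapunov exponent or large deviation estimates [DT, SS]. For $H_4$, transport is quasi-ballistic at exponentially Liouville frequencies [JZ]. I know of no earlier sub-ballistic bound for $H_4$ at Diophantine frequencies.

Our corollary uses two recent results on the spectrum of $H_4$. Theorems A and B do not depend on them.

* Becker, Jitomirskaya and Krasovsky [BJK, Theorems 1.1 and 1.2] prove $\underline{\dim}_B\Sigma\le\frac12$ for every irrational $\alpha$, and $\overline{\dim}_B\Sigma\le\frac12$ for Roth $\alpha$.
* Qu and Wang [QW, Theorem 1.1] prove $\dim_H\Sigma\ge d_0$ for almost every $\alpha$, with an absolute constant $d_0>0$.

### 1.3 New results

**Theorem A.** *Let $H$ be of Harper type.*

1. *For every irrational $\alpha$,*
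$$\beta^\pm(p)=D^\pm(1-p)\quad(0<p\le2),\qquad\beta^\pm(p)\le D^\pm(1-p)\quad(p>2).$$
2. *If $\alpha$ is Roth, then $\beta^\pm(p)=D^\pm(1-p)$ for all $p>0$.*
3. *For $H=H_4$ there is a dense $G_\delta$ set of $\alpha$ such that, for every $p>2$,*
$$\beta^+(p)\le1<2-2/p\le D^+(1-p).$$

**Theorem B.** *Let $H=H^*\in\mathcal M$.*

1. *If $H$ is smooth, then $\beta^\pm(p)\le D^\pm(1-p)$ for every irrational $\alpha$ and $0<p\le1$.*
2. *If $H$ is smooth and $\alpha$ is Roth, then $\beta^\pm(p)\ge D^\pm(1-p)$ for all $p>0$. Hence equality holds for $p\le1$.*
3. *Inequality (1.1) holds with no regularity assumption on $H$.*

**Corollary C.** *The phase-averaged exponents of the critical almost Mathieu operator satisfy the following.*

1. *For every irrational $\alpha$, $\beta^+(1)=\overline{\dim}_B\Sigma$ and $\beta^-(1)=\underline{\dim}_B\Sigma\le\frac12$.*
2. *For Roth $\alpha$ and all $p>0$, $\beta^+(p)\le\max\{\frac12,1-\frac1{2p}\}$.*
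3. *For almost every $\alpha$ and all $p\ge1$, $0<d_0\le\beta^-(p)\le\beta^+(p)<1$.*

The upper bounds concern $\Delta=\mathbb R$. The Roth condition is removed from the lower bound only for Harper type.

Sections 2–5 prove Theorems B and A(2). Sections 6–8 treat large partial quotients and prove A(1). Section 9 proves A(3) and the corollary.

Several ideas are borrowed. The tensor product embedding in Lemma 3 appears in [BGS] for another purpose, and Lemma 4 is an argument of Nash type. Lemma 6 starts from a Weyl function identity familiar from Kotani theory. Lemma 7 adapts Mazur's bound [M] to an almost conserved quantity.

## 2. Preliminaries

Fix $p>0$ and an integer $k_0\ge\max(3,p)$. Throughout, $T$ is large, $\epsilon=1/T$ and $\nu(x)=\nu(x,\epsilon)$. We write $a/q$ for a convergent of $\alpha$ and $q'>q$ for the next denominator. The smallest $q$ is $1$, and
$$\delta:=\alpha-a/q\quad\text{satisfies}\quad|\delta|<1/(qq').$$
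The number $\gamma>0$ is arbitrarily small. Implicit constants may depend on $p,\gamma,\alpha,H$, but not on $T$, energies, scales or the convergent. Except in Lemmas 1, 3, 4 and the proof of Theorem B(3), $H$ is smooth.

Cutting an interval $J$ into pieces of length at most $\epsilon$ gives
$$\int_J\nu(x)^{-1}d\mathcal N(x)\le1+T|J|.\tag{2.1}$$

Fix an even smooth $g$ with $1_{[-1/4,1/4]}\le g\le1_{[-1/2,1/2]}$. Put
$$f=g^{k_0+1},\qquad f_{E,\eta}(x)=f\Big(\frac{x-E}\eta\Big),\qquad A_y=f_{y,\epsilon}(H),\qquad S_p(T)=T\int_{\mathbb R}\mathcal E_p(A_y)\,dy.$$

### 2.1 From time to energy

**Lemma 1.** *Let $0<r\le2$ and $H=H^*\in\mathcal M$. Let $(\phi_i)$ and $(\psi_j)$ be measurable families of bounded Borel functions, indexed by $\sigma$-finite measure spaces. Suppose that for all $x,y$,*
$$\int|\phi_i(x)-\phi_i(y)|^2di\le\int|\psi_j(x)-\psi_j(y)|^2dj.$$
*Then $\int\mathcal E_r(\phi_i(H))\,di\le\int\mathcal E_r(\psi_j(H))\,dj$.*

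*Proof.* Left multiplication by $\rho_\xi(H)$ commutes with right multiplication by $H$ on $L^2(\tau)$. Let $\pi_\xi$ be their joint spectral measure at the vector $1$. Then
$$\|\rho_\xi(\phi(H))-\phi(H)\|_2^2=\int|\phi(x)-\phi(y)|^2d\pi_\xi(x,y).$$
So the conclusion holds with $\|\rho_\xi A-A\|_2^2$ in place of $\mathcal E_r(A)$. For $r<2$, use
$$\mathcal E_r(A)=c_r\int_{\mathbb R^2}\|\rho_\xi A-A\|_2^2\,|\xi|^{-2-r}d\xi.$$
For $r=2$, divide by $|\xi|^2$ and let $\xi\to0$ along each axis. Use Fatou's lemma on the left and $|e^{it}-1|\le|t|$ on the right. ∎

We have
$$\frac1{2T}\int_{-T}^T|e^{-itx}-e^{-ity}|^2dt\ \asymp\ \min(1,T|x-y|)^2\ \asymp\ T\int|f_{E,\epsilon}(x)-f_{E,\epsilon}(y)|^2dE.\tag{2.2}$$
This remains true if the last integral is restricted to $|E-x|\le\epsilon$. By Lemma 1, $M_p\asymp S_p$ for $p\le2$ and every $H=H^*\in\mathcal M$. The same holds after multiplying all functions by $1_\Delta$, because both integrals are then $\asymp1$ when exactly one of $x,y$ lies in $\Delta$.

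For smooth $H$ and any $p$, Duhamel's formula and Hölder's inequality give $\mathcal E_p(e^{-itH})\lesssim(1+|t|)^p$. In particular $\beta^+(p)\le1$. Plancherel's theorem gives
$$S_p(T)=\frac1{2\pi}\int|F(s)|^2\,\mathcal E_p(e^{-isTH})\,ds,\qquad F(s)=\int f(x)e^{isx}dx.$$
The function $F$ is Schwartz and positive on $[-1,1]$. Hence
$$M_p(T)\lesssim S_p(T)\lesssim1+T^\gamma M_p(T^{1+\gamma}).$$
So in all cases **we may compute $\beta^\pm(p)$ from $S_p$**.

### 2.2 Functional calculus

Let $H_L,H_R$ be left and right multiplication by $H$ on $L^2(\tau)$. For smooth $\phi$ put $\phi^{[1]}(x,y)=\frac{\phi(x)-\phi(y)}{x-y}$, extended continuously to the diagonal. Then
$$\partial_j\phi(H)=\phi^{[1]}(H_L,H_R)\,\partial_jH.\tag{2.3}$$
This is immediate for polynomials and follows in general by $C^1$ approximation.

Define the Cayley transform and its length scale by
$$\zeta_{E,\eta}(x)=\frac{x-E+i\eta}{x-E-i\eta},\qquad\mathcal C_{E,\eta}=\zeta_{E,\eta}(H),\qquad\ell(E,\eta)=\max_{j=1,2;\ 1\le k\le k_0}\big\{1,\|\partial_j^k\mathcal C_{E,\eta}\|^{1/k}\big\}.$$
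By the resolvent identity, $\ell$ is continuous and $\ell\lesssim1+1/\eta$. Also $\ell=1$ for $\eta\ge\eta_0$, where $\eta_0$ does not depend on $E$. Direct computation gives
$$|\zeta_{E,\eta}(x)-\zeta_{E,\eta}(y)|\gtrsim\min(1,|x-y|/\eta)\qquad\text{if }|x-E|\le100\eta.\tag{2.4}$$

Call $A$ *$L$-smooth* if $\|\partial_j^kA\|\lesssim L^k$ for $j=1,2$ and $0\le k\le k_0$.

**Lemma 2.** *Let $|y-E|\le100\eta$, $0<\eta'\le6\eta$ and $L=(\eta/\eta')\,\ell(E,\eta)$. Then $A=f_{y,\eta'}(H)$ is $L$-smooth, and*
$$\|\partial_j^kA\|_r\lesssim L^k\,\nu(y,\eta'/2)^{1/r}\qquad(r=1,2;\ 0\le k\le k_0).$$
*For $s\ge1$, the same bounds hold for $A=f_{E,6\eta}(H)e^{is(H-E)/\eta}$, with $L=s\,\ell(E,\eta)$ and the mass $\nu(E,3\eta)$.*

*Proof.* Write $\ell=\ell(E,\eta)$. For fixed $b\in C_c^\infty(\mathbb R)$, the function $b((x-E)/\eta)$ is a fixed smooth function of $\zeta_{E,\eta}(x)$ on the unit circle. Its Fourier series and Leibniz's rule show that $b((H-E)/\eta)$ is $\ell$-smooth.

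Choose real $b_1,b_2\in C_c^\infty$ with $b_1=1$ on $[-103,103]$ and $b_2(x)=x$ on $\operatorname{supp}b_1$. Put $Y_i=b_i((H-E)/\eta)$. By Duhamel's formula, $e^{itY_2}$ is $(1+|t|)\ell$-smooth. By Fourier inversion,
$$g\big((H-y)/\eta'\big)=Y_1\,g\big((E+\eta Y_2-y)/\eta'\big)$$
is $L$-smooth.

The element $A$ is the $(k_0+1)$-th power of this one. Each term in the Leibniz expansion of $\partial_j^kA$ has an undifferentiated factor, whose $L^r$ norm is at most $\nu(y,\eta'/2)^{1/r}$. For the last assertion, apply Leibniz's rule to $f_{E,6\eta}(H)e^{isY_2}$. ∎

Put
$$\lambda(x)=\inf\{T\eta\,\ell(E,\eta):\ \eta\ge\epsilon,\ |x-E|\le50\eta\}.$$
Then $\lambda(x)\le\ell(x,\epsilon)\lesssim T$. If $|x-y|\le\epsilon/2$, Lemma 2 and Hölder's inequality give $\mathcal E_p(A_y)\lesssim\lambda(x)^p\nu(y,\epsilon/2)$. Average over $x\in B(y,\epsilon/2)$ with respect to $\mathcal N$, and integrate in $y$:
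$$S_p(T)\lesssim\int\lambda(x)^p\,d\mathcal N(x).\tag{2.5}$$

Define $\Gamma_LW_m=e^{-\pi|m|^2/L^2}W_m$. This map is a Gaussian average of the $\rho_\xi$. So it is positive and unital, and
$$\|A-\Gamma_LA\|\lesssim L^{-1}\max_j\|\partial_jA\|.\tag{2.6}$$
If $A\ge0$, then $|\hat A(m)|\le\tau(A)$, and hence $\|\Gamma_LA\|\le(1+L)^2\tau(A)$. For $x\in\Sigma$, the element $A_x$ is $T$-smooth and has norm $1$. Taking $L=CT$ gives
$$\nu(x,\epsilon/2)\gtrsim T^{-2}\qquad(x\in\Sigma).\tag{2.7}$$

## 3. An uncertainty principle

Let $\mathbb E_q$ be the map that keeps only the Fourier coefficients in $q\mathbb Z^2$.

**Lemma 3.** *If $0\le A\in\mathcal M$ and $0<L\le\sqrt{qq'}$, then*
$$\Gamma_LA\le q\,\mathbb E_q\Gamma_LA.$$
*In particular,*
$$\|\Gamma_LA\|\le q\sum_m|\hat A(qm)|\qquad\text{and}\qquad\|\Gamma_LA\|\le q(1+L/q)^2\tau(A).\tag{3.1}$$

*Proof.* The rule $W_m\mapsto W_m\otimes W_m$ defines \*-homomorphisms
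$$\mathcal A_\alpha\to\mathcal A_{a/q}\otimes\mathcal A_\delta,\qquad\mathcal A_{a/q}\to\mathcal A_\alpha\otimes\mathcal A_{-\delta}.$$
The Gaussian vector in the Weyl representation gives the state $W_m\mapsto e^{-\pi|\delta||m|^2/2}$ on $\mathcal A_{\pm\delta}$. Apply this state to the second factor. We obtain positive maps $\Phi:\mathcal A_\alpha\to\mathcal A_{a/q}$ and $\Psi:\mathcal A_{a/q}\to\mathcal A_\alpha$, each of which multiplies Fourier coefficients by $e^{-\pi|\delta||m|^2/2}$.

In $\mathcal A_{a/q}$, the element $\mathbb E_qY=q^{-2}\sum_{0\le l_1,l_2<q}W_lYW_l^*$ is central. Every irreducible representation has dimension $q$, so it sends $q\mathbb E_qY$ to the scalar $\operatorname{Tr}Y$. Hence $Y\le q\mathbb E_qY$ for $Y\ge0$.

Take $Y=\Phi(A)$ and apply $\Psi$. This proves the inequality for $A\in\mathcal A_\alpha$ and $L=|\delta|^{-1/2}$. A further Gaussian smoothing gives all smaller $L$. For $A\in\mathcal M$, apply the result to $\Gamma_{L'}A\in\mathcal A_\alpha$ and let $L'\to\infty$.

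Finally, (3.1) follows from $\sum_{n\in\mathbb Z}e^{-\pi q^2n^2/L^2}\le1+L/q$. ∎

We record one consequence:
$$x\in\Sigma,\quad\nu(x)\ge\frac1{8q'}\quad\Longrightarrow\quad\nu(x)\gtrsim\frac q{(q+\lambda(x))^2}.\tag{3.2}$$
Indeed, $A_x$ is $\lambda(x)$-smooth, so $\|\Gamma_LA_x\|\ge\frac12$ for $L=C(q+\lambda(x))$. If $L\le\sqrt{qq'}$, use (3.1). Otherwise $1/q'>q/L^2$.

Let $Q(x)$ be the largest denominator $q$ with $\nu(x)\le1/(8q)$. Put $Q(x)=0$ if there is none.

**Lemma 4.** *For every $H=H^*\in\mathcal M$, we have $S_p(T)\gtrsim\int Q(x)^pd\mathcal N(x)$. The same holds with $A_y1_\Delta(H)$ and $\mathcal N|_\Delta$ throughout.*

*Proof.* Let $|x-y|\le\epsilon/2$ and $q=Q(x)\ge1$. By Cauchy–Schwarz, $\tau(A_y)^2\le\nu(x)\|A_y\|_2^2$. By (3.1),
$$\sum_me^{-\pi|m|^2/q^2}|\hat A_y(m)|^2=\tau(A_y\Gamma_qA_y)\le4q\,\tau(A_y)^2\le\tfrac12\|A_y\|_2^2.$$
The weight exceeds $3/4$ on $|m|\le q/4$. So at least a third of $\|A_y\|_2^2$ comes from $|m|>q/4$, and $\mathcal E_p(A_y)\gtrsim Q(x)^p\|A_y\|_2^2$.

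This holds for every such $x$. Hence $\mathcal E_p(A_y)\gtrsim\int Q^pf_{y,\epsilon}^2\,d\mathcal N$. Integrate in $y$. The proof with $\Delta$ is identical. ∎

**Proof of Theorem B(2) and B(3).** For Roth $\alpha$ we have $1+Q(x)\gtrsim\nu(x)^{-1/(1+\gamma)}$. So $1+S_p(T)\gtrsim I_{p'}(\epsilon)$ for each fixed $0<p'<p$.

For B(2), (2.7) gives $I_p(\epsilon)\lesssim T^{2(p-p')}I_{p'}(\epsilon)$.

For B(3), Hölder's inequality gives $I_p\le I_{p'}^{\vartheta}I_1^{1-\vartheta}$ with $\vartheta=(1-p)/(1-p')$. Moreover $I_1(\epsilon)\lesssim T$ by (2.1), which holds equally for $\mathcal N|_\Delta$.

In both cases let $p'\uparrow p$. ∎

## 4. The upper bound for $p\le1$

The idea is that only boundedly many states in each energy window can cross a given point of the chain.

Let $\chi$ be the projection onto $\ell^2(\{n\ge0\})$. The commutator $[\chi,A_\omega]$ retains exactly $|m_1|$ entries on the $m_1$-th diagonal of $A_\omega$, with the sign of $m_1$. For smooth $A$ and $Y$, Parseval's identity in $\omega$ therefore gives
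$$\int_0^1\|[\chi,A_\omega]\|_{\rm HS}^2\,d\omega=\sum_m|m_1||\hat A(m)|^2,\qquad\int_0^1\operatorname{Tr}\big(Y_\omega^*[\chi,A_\omega]\big)d\omega=-i\,\tau(Y^*\partial_1A).$$

Suppose $H$ has range $R$. Then $[\chi,H_\omega]$ has rank at most $2R$. By the resolvent identity, so does $[\chi,(\mathcal C_{E,\eta})_\omega]$, and its norm is at most $1$. The automorphism $W_m\mapsto W_{(-m_2,m_1)}$ preserves the range and exchanges the two directions. Using duality in the second identity, we obtain
$$\mathcal E_1(\mathcal C_{E,\eta})\le4R,\qquad\|\partial_j\mathcal C_{E,\eta}\|_1\le2R\tag{4.1}$$
for all $E$ and $\eta$. By (2.4) and Lemma 1,
$$\mathcal E_1(A_y)\le CR,\tag{4.2}$$
where $C$ depends only on $f$.

For general smooth $H$, let $H'$ be its Fourier truncation to range $T^\gamma$. Put $Y=A_y-f_{y,\epsilon}(H')$. By Fourier inversion and Duhamel's formula, $\|Y\|\lesssim T\|H-H'\|\lesssim T^{-1}$ and $\|\partial_jY\|\lesssim T$. So $\mathcal E_1(Y)\le\|Y\|_2\,\mathcal E_2(Y)^{1/2}\lesssim1$. Applying (4.2) to $H'$ gives
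$$\mathcal E_1(A_y)\lesssim T^\gamma.\tag{4.3}$$

Put $\tilde\epsilon=\epsilon/\log^2T$ and $\tilde\nu(x)=\nu(x,\tilde\epsilon)$. Replacing $I_p(\epsilon)$ by $I_p(\tilde\epsilon)$ does not change $D^\pm(1-p)$.

**Lemma 5.** *If $0<p\le1$ and $\operatorname{dist}(y,\Sigma)\le\epsilon/2$, then*
$$\nu(y)^{1-p}\le2\int_{B(y,2\epsilon)}\tilde\nu^{-p}\,d\mathcal N.$$

*Proof.* By (2.7), $\nu(y)\gtrsim T^{-2}$. So $\nu(y,r)$ cannot double at each of $\lfloor\log^2T\rfloor$ consecutive steps of length $\tilde\epsilon$. Hence some $r\in[\epsilon,2\epsilon]$ satisfies $\nu(y,r+\tilde\epsilon)\le2\nu(y,r)$. On $B(y,r)$ we then have $\tilde\nu\le2\nu(y,r)$. The integral is thus at least $\frac12\nu(y,r)^{1-p}$. ∎

**Proof of Theorem B(1).** We have $A_y=0$ unless $\operatorname{dist}(y,\Sigma)\le\epsilon/2$. Hölder's inequality, (4.3) and Lemma 5 give
$$\mathcal E_p(A_y)\le\|A_y\|_2^{2(1-p)}\mathcal E_1(A_y)^p\lesssim T^\gamma\int_{B(y,2\epsilon)}\tilde\nu^{-p}d\mathcal N.$$
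Integrating in $y$ gives $S_p(T)\lesssim T^\gamma I_p(\tilde\epsilon)$. ∎

Let $n(\epsilon)$ be the least number of intervals of length $\epsilon$ that cover $\Sigma$. Then $I_1(\epsilon)\le n(\epsilon)\lesssim I_1(\tilde\epsilon)$, the second inequality by Lemma 5. Therefore
$$D^+(0)=\overline{\dim}_B\Sigma,\qquad D^-(0)=\underline{\dim}_B\Sigma.\tag{4.4}$$

## 5. Resolvent decay for Harper type

From now on $H$ is of Harper type, so each $H_\omega$ is tridiagonal.

The two *diagonals* of a smooth element $A$ are the functions
$$d(\omega)=\sum_k\hat A(0,k)e^{2\pi ik\omega}\qquad\text{and}\qquad d(\omega)=\sum_k\hat A(k,0)e^{2\pi ik\omega}.$$
The first satisfies $A_\omega(n,n)=d(\omega-n\alpha)$. They are the trace-preserving conditional expectations of $A$ onto the algebras generated by $V$ and by $U$. So they preserve order, have mean $\tau(A)$, and satisfy
$$\|d^{(k)}\|_{L^1}\le(2\pi)^k\max_j\|\partial_j^kA\|_1.\tag{5.1}$$
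Put
$$w_{E,\eta}(x)=\frac{\eta^2}{(x-E)^2+\eta^2}=\frac{1-\operatorname{Re}\zeta_{E,\eta}(x)}2.$$

**Lemma 6.** *There are constants $C_0,C_1>1$ such that each of the following conditions implies $\ell(E,\eta)\le C_0q$.*

* *(a) Both diagonals $d$ of $w_{E,\eta}(H)$ satisfy $\sum_{n=0}^{q-1}d(\omega-n\alpha)\ge\frac14$ for all $\omega$.*
* *(b) $\nu(E,100\eta)\ge C_1/q$.*

*Proof.* (a) Put $z=E+i\eta$ and $G=(H_\omega-z)^{-1}$. Let $w_n=\eta\operatorname{Im}G(n,n)=d(\omega-n\alpha)$.

Suppose $\psi\in\ell^2$ solves $(H_\omega-z)\psi=0$ at all sites greater than $n$. Let $G_+$ be the resolvent of the restriction of $H_\omega$ to those sites. Put $b=H_\omega(n+1,n)$ and $m_+=|b|^2G_+(n+1,n+1)$. On those sites $\psi=-b\psi_nG_+\delta_{n+1}$, so
$$\eta\sum_{k\ge n}|\psi_k|^2=(\eta+\operatorname{Im}m_+)|\psi_n|^2.$$
Define $m_-$ likewise on the left. The Schur complement formula gives
$$G(n,n)^{-1}=H_\omega(n,n)-z-m_+-m_-,\qquad\operatorname{Im}m_\pm\ge0.$$
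Hence $w_n\le\eta/(\eta+\operatorname{Im}m_+)$, and
$$\sum_{k>n}|\psi_k|^2\le(1-w_n)\sum_{k\ge n}|\psi_k|^2.$$
This includes the case $b=0$. The mirror estimate holds on the left.

Divide $\mathbb Z$ into consecutive blocks of length $q$, with projections $\chi_i$. Apply these estimates to $\psi=G\chi_j\varphi$. By (a),
$$\|\chi_iG\chi_j\|\lesssim\eta^{-1}e^{-|i-j|/8}.$$
The derivation $\partial_1$ is represented by $i[X,\cdot]$, where $X$ is the position operator. On the $(i,j)$ block this map has norm at most $(|i-j|+1)q$. Summing over block diagonals gives $\|\partial_1^k\mathcal C_{E,\eta}\|\lesssim q^k$, since $(\mathcal C_{E,\eta})_\omega=1+2i\eta G$. Exchanging the two directions gives the bound for $\partial_2$.

(b) By (4.1) and (5.1), each diagonal $d$ of $w_{E,\eta}(H)$ has total variation at most $2\pi$. The Denjoy–Koksma inequality [H] states that
$$\Big|\sum_{n=0}^{q-1}d(\omega-n\alpha)-q\int d\,\Big|\le\operatorname{Var}d.$$
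Also $\int d\ge\nu(E,100\eta)/10001$. So (b) implies (a) if $C_1$ is large. ∎

**Proof of Theorem A(2).** For $x\in\Sigma$, take the least denominator $q\ge C_1/\nu(x)$. Lemma 6(b), the Roth condition and (2.7) give
$$\lambda(x)\le C_0q\lesssim\nu(x)^{-1-\gamma}\lesssim T^{2\gamma}\nu(x)^{-1}.$$
By (2.5), $S_p(T)\lesssim T^{2p\gamma}I_p(\epsilon)$. The opposite inequality of exponents is Theorem B(2). ∎

## 6. Ballistic motion between the scales $q$ and $q'$

When $q'\gg q$, the length scales in Lemmas 4 and 6 no longer match. The next two sections close this gap.

Put $K=2C_0$. A **window** for $q$ is a pair $(E,\eta)$ with $E\in\Sigma$ and $\ell(E,\eta)=Kq$. By Lemma 6(b), every window satisfies
$$\nu(E,100\eta)<C_1/q.\tag{6.1}$$

**Lemma 7.** *There are constants $0<h_0\le c_1\le1$ with the following property. Let $h=q/q'\le h_0$, let $(E,\eta)$ be a window for $q$, and let $1\le s\le c_1/h$. Put*
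$$u(x)=f_{E,6\eta}(x)\,e^{is(x-E)/\eta}.$$
*Then $\mathcal E_r(u(H))\gtrsim q^{r-1}s^r$ for $0<r\le2$.*

*Proof.* Put $A=f_{E,\eta}(H)$. By Lemma 2 and (6.1), $A$ is $q$-smooth and
$$\|\partial_jA\|_2\lesssim\sqrt q,\qquad\|\partial_j^kA\|_1\lesssim q^{k-1}\quad(k\le3).\tag{6.2}$$
In particular, $q|\hat A(qm)|\lesssim|m|^{-3}$ for $m\ne0$.

*Step 1: a large Fourier coefficient in $q\mathbb Z^2$.* We claim that for small $h_0$,
$$q\sum_{m\ne0}|\hat A(qm)|\ge\tfrac18.\tag{6.3}$$
Suppose not. Since $\|A\|=1$, (2.6) and (3.1) with $L=\sqrt{qq'}$ give $1-C\sqrt h\le q\tau(A)+\frac18$. So $q\tau(A)\ge\frac34$. Each diagonal $d$ of $A$ then satisfies
$$\sum_{n=0}^{q-1}d(\omega-na/q)=q\sum_l\hat d(ql)e^{2\pi iql\omega}\ge\tfrac58.$$

Replacing $a/q$ by $\alpha$ moves each point by at most $1/q'\le1/(2q)$. The arcs $J$ of length $1/q$ centred at the original points tile the circle, and $\sup_J|d'|\le q\int_J|d'|+\int_J|d''|$. By (5.1) and (6.2), the sum changes by at most
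$$\frac1{q'}\big(q\|d'\|_{L^1}+\|d''\|_{L^1}\big)\lesssim h.$$
So the new sum is at least $\frac12$. Since $w_{E,\eta}\ge\frac45f_{E,\eta}$, Lemma 6(a) gives $\ell(E,\eta)\le C_0q$. This contradicts $\ell(E,\eta)=2C_0q$ and proves (6.3).

By (6.3) and the cubic decay, some $m$ with $0<|m|\lesssim1$ has $q|\hat A(qm)|\gtrsim1$. Put $Z=W_{qm}$ and choose $j$ with $m_j\ne0$. Conjugation by $Z$ equals $\rho_\xi$ with $\xi=2\pi q\delta(-m_2,m_1)$, and $|\xi|\lesssim1/q'$. Therefore
$$|\tau(Z^*\partial_jA)|\gtrsim1,\qquad\|[\mathcal C_{E,\eta},Z]\|\lesssim h.\tag{6.4}$$

*Step 2: a Mazur bound.* Let $\Pi(\cdot)$ be the joint spectral resolution of $(H_L,H_R)$. Let $\Omega$ be the set of $(x,y)$ with at least one coordinate in $B(E,\eta/2)$. Split it into $\Omega_0$, where $|x-y|\le\eta/s$, and the rest, $\Omega_1$.

By (2.3), $\partial_jA=\Pi(\Omega)\partial_jA$. By (6.1), $\|\Pi(\Omega)Y\|_2\lesssim q^{-1/2}\|Y\|$ for all $Y\in\mathcal M$.

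On $\Omega_1$, (2.4) gives $|\zeta_{E,\eta}(x)-\zeta_{E,\eta}(y)|\gtrsim1/s$. Hence
$$\|\Pi(\Omega_1)Z\|_2\lesssim s\,\|\Pi(\Omega)[\mathcal C_{E,\eta},Z]\|_2\lesssim sh\,q^{-1/2}.$$

On $\Omega_0$, both coordinates lie where $f_{E,6\eta}=1$. So $|u^{[1]}|\ge s/(2\eta)$ there, while $|f_{E,\eta}^{[1]}|\lesssim1/\eta$. By (2.3),
$$\|\Pi(\Omega_0)\partial_jA\|_2\lesssim s^{-1}\|\partial_ju(H)\|_2.$$

Split the inner product in (6.4) over $\Omega_1$ and $\Omega_0$, and use (6.2):
$$1\lesssim sh+\frac{\|\partial_ju(H)\|_2}{s\sqrt q}.$$
For small $c_1$ this gives $\mathcal E_2(u(H))\gtrsim qs^2$. Lemma 2 gives $\mathcal E_4(u(H))\lesssim q^3s^4$. Hölder's inequality between the orders $r$, $2$ and $4$ now gives the claim. Finally, decrease $h_0$ so that $h_0\le c_1$. ∎

## 7. An isoperimetric inequality

We must also show that a window contains few energies at which $\nu(x)$ is very small.

**Lemma 8.** *Let $P$ be smooth, with $0\le P\le1$ and $\mu:=\tau(P)\le1/(64q)$. Suppose $\tau(1_{(0,1)}(P))\le v$, where $1/q'\le v\le1$. Then, with an absolute constant,*
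$$\mu\lesssim v+\frac vq\log(2/v)\,\mathcal E_2(P).$$

*Proof.* Assume $\mu>0$ and put $\mathcal D=\mathcal E_2(P)^{1/2}$. Let $\mathcal B$ be the C\*-algebra generated by the $W_{qm}$.

*Step 1: commutators.* Let $F\in\mathcal B$ have Fourier support in $|m|\le L$. Then $W_lFW_l^*=\rho_{\xi_l}F$, where $\xi_l=2\pi\delta(-l_2,l_1)$. Write $P=P'+P''$, where $P'$ contains the modes $l$ with $L|\xi_l|\le1$. Then $\|P''\|_2\lesssim L|\delta|\mathcal D$. Taylor expansion over multi-indices $\kappa$ gives
$$[P',F]=\sum_{\kappa\ne0}\frac{\partial^\kappa F}{\kappa!}\sum_{L|\xi_l|\le1}\xi_l^\kappa\hat P(l)W_l.$$
Bernstein's inequality gives $\|\partial^\kappa F\|\le L^{|\kappa|}\|F\|$. In the inner sum, $L^{|\kappa|}|\xi_l^\kappa|\le L|\xi_l|$. Hence
$$\|[P,F]\|_2\lesssim L|\delta|\,\|F\|\,\mathcal D.$$

*Step 2: pairing with $\partial_jP$.* Let $\Pi_0,\Pi_1$ be the spectral projections of $P$ at $0$ and $1$. Since $0\le\rho_\xi P\le1$, differentiation at $\xi=0$ gives
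$$\Pi_0(\partial_jP)\Pi_0=\Pi_1(\partial_jP)\Pi_1=0.$$
The projection $1-\Pi_0-\Pi_1$ has trace at most $v$. So $\partial_jP$ differs from $\Pi_0(\partial_jP)\Pi_1+\Pi_1(\partial_jP)\Pi_0$ by an element of $L^1$ norm at most $2\sqrt v\,\mathcal D$.

Also $\Pi_0F\Pi_1=\Pi_0[F,P]\Pi_1$ and $\Pi_1F\Pi_0=\Pi_1[P,F]\Pi_0$. By Step 1,
$$|\tau(F\partial_jP)|\lesssim\|F\|\big(\sqrt v\,\mathcal D+L|\delta|\mathcal D^2\big).\tag{7.1}$$

*Step 3: a test element.* Put $\Gamma=\Gamma_{\sqrt{qq'}}$, $Y=q\mathbb E_q\Gamma P$ and $Z=Y(1+Y)^{-1}\in\mathcal B$. Then $0\le Z\le1$ and $\tau(Z)\le q\mu$. Lemma 3 and the operator monotonicity of $t/(1+t)$ give $Z\ge\frac12\Gamma P$. Hence
$$2\tau(ZP)\ge\tau(P\,\Gamma P)\ge\mu-v-\frac{\pi\mathcal D^2}{qq'}.\tag{7.2}$$

*Step 4: dyadic decomposition.* Fix a smooth $\psi$ on $\mathbb R^2$ with $1_{|m|\le1}\le\psi\le1_{|m|\le2}$. Put $Z_L=\sum_m\psi(m/L)\hat Z(m)W_m$. For $L_0=\frac1{32}\sqrt{q/\mu}$,
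$$\|Z_{L_0}\|\le q\mu(1+4L_0/q)^2=\big(\sqrt{q\mu}+\tfrac18\big)^2\le\tfrac1{16}.$$

Next, $Z_{2L}-Z_L=\partial_1F_1+\partial_2F_2$, where
$$\hat F_j(m)=-i\frac{m_j}{|m|^2}\Big(\psi\Big(\frac m{2L}\Big)-\psi\Big(\frac mL\Big)\Big)\hat Z(m).$$
This multiplier has the form $L^{-1}\varphi(m/L)$ with a fixed $\varphi\in C_c^\infty$. Writing it as an integral of the $\rho_\xi$ shows $\|F_j\|\lesssim1/L$. Integration by parts and (7.1) give
$$|\tau((Z_{2L}-Z_L)P)|\lesssim\sqrt v\,\mathcal D/L+|\delta|\mathcal D^2.$$

Let $n\ge0$ be the least integer with $2^n\ge v^{-1/2}$. By Parseval's identity, $|\tau((Z-Z_{2^nL_0})P)|\le\sqrt v\,\mathcal D/L_0$. Summing the pieces,
$$\tau(ZP)\le\frac\mu{16}+C\sqrt{v\mu/q}\;\mathcal D+Cn|\delta|\mathcal D^2.$$
Combine this with (7.2), and use $|\delta|<1/(qq')\le v/q$. Absorbing the middle term by Young's inequality finishes the proof. ∎

**Lemma 9.** *Let $(E,\eta)$ be a window for $q$, with $t:=T\eta\ge1$. Put*
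$$\Lambda=\{x\in\Sigma\cap B(E,50\eta):\ \nu(x)\ge1/(8q')\}.$$
*Then $\int_\Lambda\nu^{-2}d\mathcal N\lesssim qt^2\log^3T$.*

*Proof.* Split $\Lambda$ into the sets where $v/2<\nu\le v$, with $v$ dyadic. By (2.7), only $O(\log T)$ of these are nonempty. Fix one of them, and let $\mathcal X$ be a maximal $\epsilon$-separated subset of it. This part of the integral is at most $4|\mathcal X|/v$. So it suffices to prove
$$|\mathcal X|\lesssim qvt^2\log^2T.\tag{7.3}$$

Since $|\mathcal X|\lesssim t$, we may assume $v\le1/(256q)$. On $\Lambda$ we have $\lambda\le Kqt$, so (3.2) gives $qvt^2\gtrsim1$. We may therefore discard boundedly many points.

Group the points $x\in\mathcal X$ according to the value of $\mathcal N((-\infty,x])$, in ranges of length $1/(128q)$. By (6.1) there are $O(1)$ groups. Take one group, discard at most one point, and label the rest
$$x_{-n}<\dots<x_{-1}<x_1<\dots<x_n.$$
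Let $\sigma$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put
$$\phi_i(x)=\sigma(T(x-x_{-i}))-\sigma(T(x-x_i)),\qquad P_i=\phi_i(H),\qquad\mu_i=\tau(P_i).$$
Then $0\le P_i\le1$ and $\tau(1_{(0,1)}(P_i))\le2v$. Also $\mu_i\le1/(128q)+2v\le1/(64q)$.

We have $\phi_i=1$ on $B(x_k,\epsilon)$ for $1\le k\le i-2$. These intervals overlap at most three times, so $\mu_i\ge(i-2)v/6$. Apply Lemma 8 with $8v$ in place of $v$. For $i$ at least some constant $i_0\ge3$, it gives
$$\mathcal E_2(P_i)\gtrsim\frac{q\mu_i}{v\log T}.\tag{7.4}$$

Fix a dyadic $\mu$ for which $\mathcal I=\{i\ge i_0:\mu<\mu_i\le2\mu\}$ is nonempty. The $\phi_i$ with $i\in\mathcal I$ are supported in one interval $J\subset B(E,51\eta)$, with $\mathcal N(J)\le2\mu+2v\lesssim\mu$.

By separation, $\sum_i|\phi_i'|\lesssim T$ and $n\lesssim t$. So $\sum_i|\phi_i(x)-\phi_i(y)|\lesssim t\min(1,|x-y|/\eta)$. By (2.4),
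$$\sum_{i\in\mathcal I}|\phi_i^{[1]}(x,y)|^2\lesssim t^2\,|\zeta_{E,\eta}^{[1]}(x,y)|^2\,\big(1_J(x)+1_J(y)\big).$$
By (2.3),
$$\sum_{i\in\mathcal I}\mathcal E_2(P_i)\lesssim t^2\,\mathcal N(J)\max_j\|\partial_j\mathcal C_{E,\eta}\|^2\lesssim t^2\mu q^2.$$
Comparison with (7.4) gives $|\mathcal I|\lesssim qvt^2\log T$. There are $O(\log T)$ values of $\mu$, so (7.3) follows. ∎

## 8. Proof of Theorem A(1)

Call $q$ *resonant* if $q/q'\le h_0$. For resonant $q$ put
$$\Sigma_q=\{x\in\Sigma:\ \ell(x,\epsilon)>Kq\}.$$
Since $\ell(x,\epsilon)\lesssim T$, only $O(\log T)$ of these sets are nonempty.

By continuity of $\ell$, each $x\in\Sigma_q$ is the centre of a window $(x,\eta)$ with $\epsilon<\eta<\eta_0$. The Vitali covering lemma gives a finite family $\mathcal W_q$ of such windows, for which the intervals $B(E,10\eta)$ are disjoint and the intervals $B(E,50\eta)$ cover $\Sigma_q$.

To each window in $\mathcal W_q$ attach the number
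$$s=\min(T\eta,\ c_1q'/q)\ge1$$
and the function $u$ of Lemma 7. This function is supported in $B(E,3\eta)$ and satisfies
$$|u(x)-u(y)|\lesssim\min(1,T|x-y|).\tag{8.1}$$
Put $\Theta_q=\sum_{\mathcal W_q}q^{p-1}s^p$ and $\Theta=\sum_q\Theta_q$. We prove four estimates.

**(i) For all $p$: $S_p(T)\lesssim I_p(\epsilon)+\Theta$.**

Given $x\in\Sigma$, choose $q$ with $C_1/q'\le\nu(x)<C_1/q$. Lemma 6(b), applied to $q'$, gives $\lambda(x)\le C_0q'$.

If $q$ is not resonant, or if $x\notin\Sigma_q$, then $\lambda(x)\lesssim q\lesssim1/\nu(x)$. Otherwise $x\in B(E,50\eta)$ for a window in $\mathcal W_q$, and
$$\lambda(x)\lesssim\min(q',T\eta q)\lesssim sq.$$
Each such interval has mass $O(1/q)$ by (6.1). Now apply (2.5).

**(ii) For $p\ge1$: $\Theta_q\lesssim I_p(\tilde\epsilon)$.**

For each window,
$$s\lesssim\mathcal E_1(u(H))\lesssim T\int_{B(E,4\eta)}\mathcal E_1(A_y)\,dy\lesssim\int_{B(E,10\eta)}\tilde\nu^{-1}d\mathcal N.$$
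The first inequality is Lemma 7. The second follows from Lemma 1, (8.1) and the restricted form of (2.2). The third follows from (4.2) and Lemma 5 with exponent $1$.

Hölder's inequality and (6.1) now give $q^{p-1}s^p\lesssim\int_{B(E,10\eta)}\tilde\nu^{-p}d\mathcal N$. Sum over the disjoint intervals.

**(iii) For $p\le2$: $I_p(\epsilon)\lesssim1+S_p(T)+\Theta\log^3T$.**

Points with $\nu(x)>1/8$ contribute $O(1)$. For any other $x\in\Sigma$ put $q=Q(x)$, so that $1/(8q')<\nu(x)\le1/(8q)$.

If $q$ is not resonant, then $1/\nu(x)\lesssim Q(x)$. If $q$ is resonant and $x\notin\Sigma_q$, the same bound follows from (3.2). By Lemma 4, these points contribute $O(S_p(T))$.

Each remaining point lies in the set $\Lambda$ of a window in some $\mathcal W_q$. Lemma 9, (6.1) and the bound $1/\nu\le8q'$ on $\Lambda$ give
$$\int_\Lambda\nu^{-2}d\mathcal N\lesssim\min\big(q(T\eta)^2\log^3T,\ q'^2/q\big)\lesssim qs^2\log^3T.$$
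By Hölder's inequality and (6.1), $\int_\Lambda\nu^{-p}d\mathcal N\lesssim q^{p-1}s^p\log^3T$. Sum over the windows.

**(iv) For $p\le2$: $\Theta_q\lesssim S_p(T)$.**

The functions $u$ attached to $\mathcal W_q$ have disjoint supports. By (8.1),
$$\sum_u|u(x)-u(y)|^2\lesssim\min(1,T|x-y|)^2.$$
Lemma 7, Lemma 1 and (2.2) give $\Theta_q\lesssim\sum_u\mathcal E_p(u(H))\lesssim S_p(T)$.

**Conclusion.** There are $O(\log T)$ relevant values of $q$, and $I_p(\epsilon)\le I_p(\tilde\epsilon)$. Hence
$$S_p(T)\lesssim I_p(\tilde\epsilon)\log T\quad(p\ge1),\qquad I_p(\epsilon)\lesssim(1+S_p(T))\log^4T\quad(p\le2).$$
The upper bound for $p<1$ is Theorem B(1). This proves Theorem A(1). ∎

## 9. Sharpness and the corollary

**Proof of Theorem A(3).** The obstruction is the Dirac cone at energy $0$. Let $a/q$ be any reduced fraction with $q$ even. The density of states $\mathcal N_{a/q}$ of $H_4$ is the average over $\xi\in[0,2\pi]^2$ of the normalized eigenvalue counting measures of the $q\times q$ Bloch matrices $H(\xi)$. We use Chambers' classical formula
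$$\det(E-H(\xi))=\Xi(E)-2\cos q\xi_1-2\cos q\xi_2.$$
For even $q$, the polynomial $\Xi$ is even and $|\Xi(0)|=4$; see [CEY, vM].

In particular, some $H(\xi)$ has eigenvalue $0$. Eigenvalues are Lipschitz in $\xi$, so $\mathcal N_{a/q}((-r,r))\ge c_qr^2$ for small $r$.

Conversely, an eigenvalue in $[-2r,2r]$ forces $|2\cos q\xi_1+2\cos q\xi_2|\ge4-O_q(r^2)$. This set of $\xi$ has measure $O_q(r^2)$. Hence $\mathcal N_{a/q}([-2r,2r])\le C_qr^2$.

Let $G_n$ be the set of $\alpha\in(0,1)$ for which some $r<1/n$ satisfies
$$\mathcal N_\alpha((-r,r))>r^{2+1/n},\qquad\mathcal N_\alpha([-2r,2r])<r^{2-1/n}.$$
The moments of $\mathcal N_\alpha$ are continuous in $\alpha$, so $\mathcal N_\alpha$ is weakly continuous and $G_n$ is open. It contains every fraction with even denominator, so it is dense.

The irrational points of $\bigcap_nG_n$ form a dense $G_\delta$ set. For such $\alpha$ and the corresponding $r$,
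$$I_p(r)\ge\frac{\mathcal N_\alpha((-r,r))}{\mathcal N_\alpha([-2r,2r])^p}\ge r^{2-2p+(1+p)/n}.$$
Thus $D^+(1-p)\ge2-2/p$, while $\beta^+(p)\le1$ always. ∎

**Proof of Corollary C.** Part 1 follows from Theorem A(1), (4.4) and [BJK].

For Roth $\alpha$, the same results give $\beta^+(1)\le\frac12$. By Jensen's inequality $\beta^\pm$ is nondecreasing, which gives part 2 for $p\le1$. For $1<p<k$, write $p=\vartheta+(1-\vartheta)k$. Then
$$M_p\le M_1^\vartheta M_k^{1-\vartheta}\lesssim T^{p-\vartheta/2+\gamma}.$$
As $k\to\infty$ we have $\vartheta\to1$, which gives part 2 for $p>1$.

Almost every $\alpha$ is Roth. So part 3 follows from part 2, monotonicity, $\underline{\dim}_B\ge\dim_H$ and [QW]. ∎
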